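# Nielsen realization of solvable groups of mapping classes by area-preserving diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a compact oriented surface of hyperbolic type, possibly with boundary and marked points. We prove that every solvable, and more generally every amenable, subgroup of its mapping class group is realized by a group of area-preserving $C^\infty$ diffeomorphisms. In fact, a homomorphism into the mapping class group lifts to such diffeomorphisms whenever its source has an amenable normal subgroup whose quotient is virtually a direct product of free groups. In particular, surface bundles with amenable monodromy are flat. We also show that on a closed surface a solvable group with a pseudo-Anosov component has a real-analytic realization if and only if it is virtually cyclic.

## 1. Introduction

Let $S$ be a compact connected oriented surface, $\omega$ an area form on $S$, and $P\subset\operatorname{Int}S$ a finite set with $\chi(S\setminus P)<0$. Write $\mathcal D(S,P)$ for the group of orientation-preserving $C^\infty$ diffeomorphisms that leave $P$ invariant and equal the identity near $\partial S$. Let $\mathcal D_\omega(S,P)$ be the subgroup preserving $\omega$, and let
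$$\operatorname{Mod}(S,P)=\pi_0\mathcal D(S,P)$$
be the mapping class group.

The *generalized Nielsen realization problem* asks over which subgroups the projection $\mathcal D(S,P)\to\operatorname{Mod}(S,P)$ has a section. More generally, it asks which homomorphisms $\Gamma\to\operatorname{Mod}(S,P)$ lift to diffeomorphisms, that is, which surface bundles are flat. See the survey by K. Mann and B. Tshishiku [MT]. The principal positive result is the following.

**Theorem 1.1** (S. Kerckhoff [Ke]). *If $S$ is closed, then every finite subgroup of $\operatorname{Mod}(S,P)$ is realized by automorphisms of some complex structure on $S$.*

Large subgroups often cannot be realized. For the whole group in high genus this was proved by S. Morita [Mo], and in lower regularity by J. Franks and M. Handel [FH1] and by V. Markovic [Ma]. M. Bestvina, T. Church and J. Souto [BCS] showed that the point-pushing surface group is not realized by diffeomorphisms. N. Salter and B. Tshishiku [ST] proved the same for braid groups on at least five strands. L. Chen [Ch] ruled out area-preserving realizations of pure braid groups on sufficiently many strands.

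Among infinite subgroups, free groups lift trivially, and commuting pure mapping classes have commuting representatives by the structure theory of J. Birman, A. Lubotzky and J. McCarthy [BLM]. That theory therefore realizes a subgroup of finite index in any solvable group of mapping classes. However, the passage from a subgroup of finite index to the whole group is already the entire content of Theorem 1.1. To our knowledge it has not been carried out for infinite solvable groups.

We settle the realization problem for all solvable, and all amenable, subgroups, with smooth area-preserving realizations (Corollary 4.3). This is a special case of a lifting theorem for a wider class of groups (Theorem 4.2). We do not solve the problem for arbitrary subgroups. In particular, we obtain no general result on bundles over closed surfaces of higher genus.

The proof cuts $S$ along a maximal invariant system of curves. On each piece, the group can be assembled from finite groups along a tree, and we realize it by maps that are rotations near the cuts. These rotations are then joined by shears of one fixed profile. Such shears form a group containing exactly one representative of each multitwist, which forces all the required relations.

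The main tools are Theorem 1.1, the subgroup theory of [BLM], [Mc] and [Iv], Bass–Serre theory [Se], and Moser's method [Mos]. The results are stated in §4.

## 2. Algebraic preliminaries

**Lifting along trees.** We call a homomorphism $\rho:\Gamma\to M$ *arboreal* if $\Gamma$ acts without inversions on a tree so that every vertex stabilizer has finite image under $\rho$.

A virtually free group, of any rank, acts on a tree with finite stabilizers [DD, Chapter IV]. Hence every homomorphism that factors through a virtually free group is arboreal. Finite and virtually cyclic groups count as virtually free.

**Lemma 2.1.** *Let $p:\mathcal R\to M$ be an epimorphism with the following properties.*

* (E) *$p$ has a section over every finite subgroup of $M$.*
* (U) *Any two sections over the same finite subgroup are conjugate by an element of $\ker p$.*

*Then every arboreal homomorphism $\rho:\Gamma\to M$ lifts to $\mathcal R$.*

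*Proof.* By [Se], $\Gamma$ is the fundamental group of a graph of groups whose vertex groups $\Gamma_v$ have finite images. Choose a maximal tree $T$ in this graph. Then $\Gamma$ is generated by the groups $\Gamma_v$ and by letters $t_e$, one for each edge. The defining relations are
$$t_e\,a^-\,t_e^{-1}=a^+\quad(a\in\Gamma_e),\qquad t_e=1\quad(e\in T),$$
where $a^-$ and $a^+$ are the images of $a$ in the initial and terminal vertex groups of $e$.

By (E), choose a section $s_v$ over each $\rho(\Gamma_v)$. Fix a root of $T$ and proceed by induction on the distance from it. By (U), we can conjugate $s_v$ by an element of $\ker p$ so that it agrees with the section at the preceding vertex on the image of their common edge group. The maps $s_v\circ\rho$ then satisfy the relations for all $e\in T$.

Let $e\notin T$ go from $v$ to $w$, and choose $r\in p^{-1}(\rho(t_e))$. The maps
$$x\mapsto s_w(x),\qquad x\mapsto r\,s_v\bigl(\rho(t_e)^{-1}x\rho(t_e)\bigr)\,r^{-1}$$
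are sections over the finite group $\rho(\Gamma_e^+)$. By (U), some $k\in\ker p$ conjugates the second into the first. Sending $t_e$ to $kr$ satisfies the relations for $e$. ∎

**Subgroups of mapping class groups.** A simple closed curve in $S\setminus P$ is *essential* if it is not boundary parallel and does not bound a disk with at most one marked point. A *multicurve* is a possibly empty set of distinct isotopy classes of essential curves having disjoint representatives.

A group of mapping classes is *reducible* if it preserves a non-empty multicurve, and *irreducible* otherwise. An abstract group is *small* if it has no non-abelian free subgroup. Amenable groups are small, and so are subgroups and quotients of small groups.

In the rest of this section, $X$ is a closed connected oriented surface, $Q\subset X$ is finite, $\chi(X\setminus Q)<0$, and $M=\operatorname{Mod}(X,Q)$.

**Theorem 2.2** ([BLM], [Mc], [Iv]).

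1. *$M$ has a torsion-free subgroup of finite index. Every small subgroup of $M$ is finitely generated and virtually abelian.*
2. *An infinite subgroup of $M$ is irreducible if and only if it contains a pseudo-Anosov element.*
3. *Every infinite reducible subgroup $A$ has a non-empty canonical multicurve $\sigma(A)$. It does not change on passing to a subgroup of finite index, and $\sigma(hAh^{-1})=h\sigma(A)$ for $h\in M$.*
4. *The stabilizer of the pair of invariant projective measured foliations of a pseudo-Anosov element is virtually cyclic. If two pseudo-Anosov elements have different pairs, then suitable powers of them generate a free group of rank two.*

Call a subgroup of $M$ *large* if it contains two pseudo-Anosov elements with different pairs. Subgroups of finite index in a large group are large. By (2) and (4), an irreducible subgroup is finite, virtually cyclic, or large.

The centralizer of a large subgroup is finite. Indeed, it lies in the stabilizers of two different pairs. If it were infinite, the two pseudo-Anosov elements would have a common non-trivial power, and hence the same pair.

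**Lemma 2.3.** *Let $H\subset M$ be large and let $A\subset H$ be an infinite subgroup commensurable with all its $H$-conjugates. Then $A$ is large.*

*Proof.* If $A$ were reducible, then $H$ would preserve $\sigma(A)$, which is impossible. So $A$ contains a pseudo-Anosov element $f$. Since $H$ is not virtually cyclic, some $h\in H$ moves the pair of $f$. A non-trivial power of $hfh^{-1}$ belongs to $A$, so $A$ is large. ∎

**Two classes of groups.** Consider the following conditions on a group $\Gamma$.

* **(A)** $\Gamma$ has a small normal subgroup $R$ such that $\Gamma/R$ is virtually a direct product of finitely many free groups.
* **(B)** $\Gamma$ acts on a locally finite tree with small vertex stabilizers.

No finite generation is assumed, and the free groups in (A) may be trivial or cyclic. Condition (A) holds for amenable groups, virtually free groups, torus knot groups, and finite direct products of these. Condition (B) holds for all Baumslag–Solitar groups.

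Both conditions pass to subgroups of finite index. For (A), this is because a subgroup of finite index in a direct product contains a product of subgroups of finite index in the factors.

**Lemma 2.4.** *If $\Gamma$ satisfies (A) or (B), then every homomorphism $\rho:\Gamma\to M$ with irreducible image is arboreal.*

*Proof.* If the image is finite or virtually cyclic, there is nothing to prove. So assume that it is large.

Suppose (B) holds. After subdividing the tree, there are no inversions. By local finiteness, every vertex stabilizer is commensurable with its conjugates. Its image is small, and therefore finite by Lemma 2.3.

Suppose (A) holds. We show that $\rho$ factors through a virtually free group. By Lemma 2.3, $\rho(R)$ is finite. After dividing $\Gamma$ by $R\cap\ker\rho$, we may assume that $R$ is finite and that $\rho$ is injective on $R$.

The preimage of a torsion-free subgroup of finite index in $M$ then meets $R$ trivially, so it embeds in $\Gamma/R$ with finite index. Consequently $\Gamma$ has a subgroup of finite index
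$$\Pi=F_1\times\dots\times F_n$$
such that every $F_i$ is free and $\rho(\Pi)$ is torsion-free and large.

One of the factors, say $F$, has infinite image. This image is normal in $\rho(\Pi)$, so it is large by Lemma 2.3. Let $E$ be the product of the other factors. The group $\rho(E)$ centralizes $\rho(F)$, so it is finite and hence trivial. Thus $\rho|_\Pi$ factors through the projection $\operatorname{pr}:\Pi=F\times E\to F$.

For $\gamma\in\Gamma$ put
$$F'=\Pi\cap\gamma F\gamma^{-1},\qquad E'=\Pi\cap\gamma E\gamma^{-1}.$$
The group $F'$ has finite index in $\gamma F\gamma^{-1}$. Hence $\rho(F')$ is large and $\operatorname{pr}(F')$ is non-abelian. A non-abelian subgroup of a free group has trivial centralizer. Since $E'$ commutes with $F'$, we get $\operatorname{pr}(E')=1$, that is,
$$\Pi\cap\gamma E\gamma^{-1}\subset E\qquad\text{for all }\gamma\in\Gamma. \tag{2.1}$$

Let $\Pi_0$ be the intersection of all conjugates of $\Pi$, and put $K=E\cap\Pi_0$. By (2.1), $K$ is normal in $\Gamma$, and it lies in $\ker\rho$. The group $\Pi_0/K$ embeds in $F$ and has finite index in $\Gamma/K$. Thus $\Gamma/K$ is virtually free. ∎

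## 3. Diffeomorphisms that are rotations near marked points

Let $X$ be a closed oriented surface and $Q\subset X$ a finite set. A *structure* $\mathfrak s$ on $(X,Q)$ consists of:

* a positive area form giving area $1$ to each component of $X$;
* for each $q\in Q$, a germ of an area-preserving coordinate $z_q:(X,q)\to(\mathbb C,0)$, defined up to a rotation of $\mathbb C$.

Let $\mathcal R(X,Q,\mathfrak s)$ be the group of diffeomorphisms preserving $Q$ and $\mathfrak s$. Its elements preserve the area form and, in the chosen coordinates, are rotations near the points of $Q$.

In this section $X$ is connected and $\chi(X\setminus Q)<0$. All isotopies fix $Q$.

**Lemma 3.1.** *Let $F\subset\mathcal D(X,Q)$ be a finite group.*

1. *There is an $F$-invariant structure.*
2. *If $\mathfrak s$ and $\mathfrak s'$ are $F$-invariant structures, then $k^*\mathfrak s=\mathfrak s'$ for some diffeomorphism $k$ that commutes with $F$ and is isotopic to the identity.*

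*Proof.* (1) At one point of each $F$-orbit in $Q$, choose an oriented coordinate in which the stabilizer acts by rotations. Transport it along the orbit. Take an area form of total area $1$ that is standard in these coordinates near $Q$, and average it over $F$.

(2) We first match the coordinates. Fix $q\in Q$. Each element of its stabilizer is a rotation through the same angle in $z_q$ and in $z'_q$. Hence the germ $\theta=z'_q\circ z_q^{-1}$ commutes with this finite rotation group.

The family $\theta(tz)/t$ joins $\theta$ to its linear part through germs with the same property. The centralizer of a finite rotation group in $GL^+(2,\mathbb R)$ is either $GL^+(2,\mathbb R)$ or $\mathbb C^*$, so it is connected. We obtain a smooth equivariant path of germs from the identity to $\theta$.

The generating vector field of this path is invariant under the stabilizer and vanishes at $q$. Multiply it by a radial cutoff and transport it along the orbit of $q$. Doing this for every orbit and integrating, we reduce to the case where $\mathfrak s$ and $\mathfrak s'$ have the same coordinates.

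Their area forms $\nu,\nu'$ now agree near $Q$ and have equal integrals. Write $\nu-\nu'=d\beta$. The form $\beta$ is closed near $Q$, so after subtracting an exact form we may assume that it vanishes there. Average $\beta$ over $F$. Put $\nu_t=(1-t)\nu'+t\nu$ and define $V_t$ by $\iota_{V_t}\nu_t=-\beta$. The flow of $V_t$ is equivariant and is the identity near $Q$. Its time-one map pulls $\nu$ back to $\nu'$. ∎

The next statement is classical. We include its proof.

**Lemma 3.2.** *Any two sections $s_0,s_1$ of $\mathcal D(X,Q)\to\operatorname{Mod}(X,Q)$ over a finite subgroup $F$ are conjugate by a diffeomorphism isotopic to the identity.*

*Proof.* Choose an $s_i(F)$-invariant complex structure $J_i$ for $i=0,1$. By Teichmüller's theorem there is a unique extremal quasiconformal map $f:(X,J_0)\to(X,J_1)$ isotopic to the identity relative to $Q$. For $a\in F$, the map $s_1(a)fs_0(a)^{-1}$ has the same isotopy class and the same dilatation. Hence $f$ is equivariant.

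Therefore $f$ descends to a homeomorphism of the quotient Riemann surfaces. Mark on them the branch values and the images of $Q$. Relative to these marked points, the homeomorphism is isotopic to a diffeomorphism that is holomorphic near each of them.

Lift this isotopy, starting from $f$. By uniqueness of lifts it stays equivariant. Its final map is biholomorphic near the branch points, so it is a diffeomorphism of $X$. It is topologically isotopic to the identity, and hence smoothly isotopic to it. ∎

**Proposition 3.3.** *Every arboreal homomorphism into $\operatorname{Mod}(X,Q)$ lifts to $\mathcal R=\mathcal R(X,Q,\mathfrak s)$.*

*Proof.* We check the hypotheses of Lemma 2.1.

Let $f\in\mathcal D(X,Q)$. Lemma 3.1(2), applied to the trivial group, gives $k$ isotopic to the identity with $k^*f^*\mathfrak s=\mathfrak s$. Then $fk\in\mathcal R$, so $\mathcal R\to\operatorname{Mod}(X,Q)$ is onto.

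To prove (E), realize a finite subgroup by Theorem 1.1 and choose an invariant structure by Lemma 3.1(1). Then carry that structure to $\mathfrak s$ by a diffeomorphism isotopic to the identity.

To prove (U), let $s_0,s_1$ be sections over $F$ with values in $\mathcal R$. By Lemma 3.2, $s_1=fs_0f^{-1}$ with $f$ isotopic to the identity. Both $\mathfrak s$ and $f^*\mathfrak s$ are $s_0(F)$-invariant. Choose $k$ as in Lemma 3.1(2), commuting with $s_0(F)$ and satisfying $k^*f^*\mathfrak s=\mathfrak s$. Then $fk$ belongs to $\mathcal R$, is isotopic to the identity, and conjugates $s_0$ to $s_1$. ∎

## 4. Main results

We return to the triple $(S,P,\omega)$ of §1. Let $\mathcal C$ be a multicurve. Cut $S$ along $\mathcal C$ and collapse every boundary circle, old or new, to a point. The result is a closed, possibly disconnected, surface $X$. Let $Q$ consist of $P$ and the new points.

The components $(X_v,Q_v)$ are called the *pieces* of $\mathcal C$. Each of them satisfies $\chi(X_v\setminus Q_v)<0$.

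Suppose that the image of $\rho:\Gamma\to\operatorname{Mod}(S,P)$ preserves $\mathcal C$. Then $\Gamma$ permutes the pieces. The stabilizer $\Gamma_v$ of a piece has finite index in $\Gamma$, and $\rho$ induces a homomorphism
$$\rho_v:\Gamma_v\to\operatorname{Mod}(X_v,Q_v).$$

**Theorem 4.1** (Reduction to pieces). *If every $\rho_v$ is arboreal, then $\rho$ lifts to $\mathcal D_\omega(S,P)$.*

**Theorem 4.2** (Lifting theorem). *If $\Gamma$ satisfies (A) or (B), or is a free product of such groups, then every homomorphism $\Gamma\to\operatorname{Mod}(S,P)$ lifts to $\mathcal D_\omega(S,P)$.*

These theorems are proved in §5 and §6.

**Corollary 4.3.** *Every solvable or amenable subgroup of $\operatorname{Mod}(S,P)$ is realized by a subgroup of $\mathcal D_\omega(S,P)$.*

*Proof.* Such a subgroup $\Gamma$ satisfies (A) with $R=\Gamma$. Apply Theorem 4.2 to its inclusion. ∎

**Corollary 4.4.** *Let $E\to B$ be a smooth bundle over a connected manifold whose fibres are closed oriented surfaces of genus at least two. Suppose that $\pi_1B$ or the monodromy group satisfies (A) or (B). Then the bundle has a flat connection with area-preserving holonomy.*

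*Proof.* By Theorem 4.2, the monodromy homomorphism lifts to area-preserving diffeomorphisms. The suspension of the lift is a flat bundle with the same monodromy. The identity component of the diffeomorphism group of the fibre is contractible [EE], so the two bundles are isomorphic. ∎

This applies, for example, to all such bundles over closed flat manifolds and infra-solvmanifolds.

**Corollary 4.5.** *Suppose that every piece of $\mathcal C$ is a sphere with three or four marked points or a torus with one marked point. Then the full stabilizer of $\mathcal C$ is realized in $\mathcal D_\omega(S,P)$.*

*Proof.* The mapping class groups of these pieces are virtually free [FM, §2.2]. So Theorem 4.1 applies. ∎

Examples are the stabilizer of a separating curve on the closed surface of genus two and, with $\mathcal C=\varnothing$, the braid group on three strands.

**Analytic realizations.** The next theorem, proved in §7, shows in particular that $C^\infty$ cannot be replaced by real-analytic in Corollary 4.3.

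**Theorem 4.6.** *Let $S$ be a closed real-analytic surface of genus at least two, let $P=\varnothing$, and let $\omega$ be analytic.*

1. *Every arboreal homomorphism into $\operatorname{Mod}(S)$ lifts to the group of analytic diffeomorphisms preserving $\omega$.*
2. *Let $H\subset\operatorname{Mod}(S)$ be a solvable or amenable subgroup containing an element with a pseudo-Anosov component. Then $H$ is realized by analytic diffeomorphisms if and only if it is virtually cyclic.*

**Remark 4.7.** Two natural enlargements of condition (A) are impossible. Free groups cannot be replaced by closed surface groups, because the point-pushing subgroup does not lift [BCS]. Direct products cannot be replaced by iterated semidirect products, because pure braid groups have this form and in general have no area-preserving realization [Ch].

## 5. Proof of Theorem 4.1

Let $\operatorname{Mod}(X,Q)$ be the mapping class group of the possibly disconnected surface $X$, where components may be permuted. Cutting defines a homomorphism
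$$\kappa:\operatorname{Stab}(\mathcal C)\to\operatorname{Mod}(X,Q).$$
We use the following standard fact [FM, §§3.5–3.6].

> **(K)** The kernel of $\kappa$ is a free abelian group. The Dehn twists about the curves of $\mathcal C$ and about the components of $\partial S$ form a basis of it.

Put $\bar\rho=\kappa\circ\rho$ and fix a structure $\mathfrak s$ on $(X,Q)$.

**Step 1. An action on the pieces.** Choose one piece $X_v$ in each $\Gamma$-orbit. By Proposition 3.3, $\rho_v$ has a lift $\lambda_v$ preserving the structure on $X_v$.

For every $w$ in the orbit of $v$, choose $\gamma_w\in\Gamma$ with $\gamma_wv=w$. By Lemma 3.1(2), the isotopy class of $\bar\rho(\gamma_w)|_{X_v}$ contains a structure-preserving diffeomorphism $f_w:X_v\to X_w$. For $\gamma\in\Gamma$ define
$$\lambda(\gamma)|_{X_w}=f_{\gamma w}\circ\lambda_v\bigl(\gamma_{\gamma w}^{-1}\,\gamma\,\gamma_w\bigr)\circ f_w^{-1}.$$
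In a composition of two such maps the intermediate factors cancel. So $\lambda:\Gamma\to\mathcal R(X,Q,\mathfrak s)$ is a homomorphism, and it lifts $\bar\rho$.

**Step 2. A model of $S$.** Near a point $q\in Q\setminus P$ use the coordinates
$$x_q=\frac{\arg z_q}{2\pi}\in\mathbb R/\mathbb Z,\qquad s_q=\pi|z_q|^2 .$$
In them the area form is $ds_q\wedge dx_q$. Replace each such $q$ by the circle $s_q=0$. We obtain a compact surface $Y$ whose area form is smooth and non-degenerate up to the boundary.

Each $\lambda(\gamma)$ induces a diffeomorphism of $Y$. Near a boundary circle it has the form
$$(x,s)\mapsto(x+\theta,s) \tag{5.1}$$
with a constant $\theta\in\mathbb R/\mathbb Z$.

Let $c\in\mathcal C$ correspond to the points $q_+,q_-\in Q$. Take an annulus $A_c=(\mathbb R/\mathbb Z)\times[-1,1]$ with coordinates $(x,y)$ and area form $dy\wedge dx$. Attach it to $Y$ so that its coordinates continue across the two ends as
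$$(x,y)=(x_{q_+},\,1+s_{q_+}),\qquad (x,y)=(-x_{q_-},\,-1-s_{q_-}).$$
For each component $c$ of $\partial S$, attach such an annulus along the end $y=1$ only.

The resulting surface carries a smooth area form. Identify it with $S$ by a diffeomorphism that sends the core of each $A_c$ to a curve isotopic to $c$ and induces the identity class on $(X,Q)$.

By Moser's theorem, a constant multiple of the new form is carried to $\omega$ by a diffeomorphism isotopic to the identity relative to $P\cup\partial S$. Conjugation by this diffeomorphism preserves $\mathcal D(S,P)$ and acts trivially on $\operatorname{Mod}(S,P)$. We may therefore assume that $\omega$ is the form just constructed.

**Step 3. Extension over the annuli.** Fix a smooth odd function $\mu:[-1,1]\to\mathbb R$ equal to $1/2$ near $1$. Call a map between two of the annuli *standard* if it has the form
$$T_{\varepsilon,a,b}(x,y)=\bigl(\varepsilon(x+a+b\mu(y)),\ \varepsilon y\bigr),\qquad \varepsilon=\pm1,\quad a\in\mathbb R/\mathbb Z,\quad b\in\mathbb R.$$
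Standard maps preserve the area form. Since $\mu$ is odd,
$$T_{\varepsilon',a',b'}\circ T_{\varepsilon,a,b}=T_{\varepsilon'\varepsilon,\ a+\varepsilon a',\ b+b'}. \tag{5.2}$$

A *standard extension* of $\lambda(\gamma)$ is an element of $\mathcal D_\omega(S,P)$ that equals $\lambda(\gamma)$ on $Y$ and is standard on every annulus. We now determine all of them.

Since $\lambda(\gamma)$ represents $\bar\rho(\gamma)$, it sends the pair $\{q_+,q_-\}$ of a curve $c$ to the pair $\{q'_+,q'_-\}$ of the curve $c'=\rho(\gamma)c$. Put $\varepsilon=1$ if $q_+\mapsto q'_+$, and $\varepsilon=-1$ otherwise. Let $\theta_\pm$ be the angles in (5.1) at $q_\pm$.

In the coordinates of $A_c$ and $A_{c'}$, the map $\lambda(\gamma)$ is given near the two ends by
$$\bigl(\varepsilon(x+\theta_+),\varepsilon y\bigr)\ \text{ for }y\ge1,\qquad \bigl(\varepsilon(x-\theta_-),\varepsilon y\bigr)\ \text{ for }y\le-1.$$
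Hence $T_{\varepsilon,a,b}$ extends it smoothly exactly when
$$a+b/2=\theta_+,\qquad a-b/2=-\theta_-\qquad\text{in }\mathbb R/\mathbb Z. \tag{5.3}$$
For an annulus adjacent to $\partial S$, the same equations apply with $\varepsilon=1$ and $\theta_-=0$. In that case the second equation says that the map is the identity near $\partial S$.

The system (5.3) is always solvable. The number $b$ may be any real representative of $\theta_++\theta_-$, and it determines $a$.

Increasing $b$ by $1$ amounts to composing with $T_{1,-1/2,1}$, which represents a Dehn twist about $c$ or its inverse. The choices on different annuli are independent. By (K), we obtain the following statement.

> **(∗)** Taking isotopy classes is a bijection from the set of standard extensions of $\lambda(\gamma)$ onto the coset $\kappa^{-1}(\bar\rho(\gamma))$.

**Step 4. The lift.** The class $\rho(\gamma)$ belongs to this coset. Let $\tilde\rho(\gamma)$ be the unique standard extension of $\lambda(\gamma)$ that represents it.

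By (5.2), the composition $\tilde\rho(\gamma)\tilde\rho(\delta)$ is a standard extension of $\lambda(\gamma\delta)$. It represents $\rho(\gamma\delta)$, so by (∗) it equals $\tilde\rho(\gamma\delta)$. Thus $\tilde\rho:\Gamma\to\mathcal D_\omega(S,P)$ is a homomorphism lifting $\rho$. ∎

## 6. Proof of Theorem 4.2

A homomorphism from a free product can be lifted on each factor separately. So assume that $\Gamma$ satisfies (A) or (B), and let $\rho:\Gamma\to\operatorname{Mod}(S,P)$ be a homomorphism.

The number of curves in a multicurve is bounded in terms of $(S,P)$. Hence there is a maximal $\rho(\Gamma)$-invariant multicurve $\mathcal C$, possibly empty.

We claim that every group $\rho_v(\Gamma_v)$ is irreducible. Suppose that it preserves a non-empty multicurve $\mathcal C'$ in $(X_v,Q_v)$. The curves of $\mathcal C'$ are essential in $S$, disjoint from those of $\mathcal C$, and not isotopic to any of them. The translate $\rho(\gamma)\mathcal C'$ lies in the piece $X_{\gamma v}$ and depends only on that piece. Therefore
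$$\mathcal C\cup\bigcup_{\gamma\in\Gamma}\rho(\gamma)\mathcal C'$$
is a larger invariant multicurve, which is a contradiction.

Each $\Gamma_v$ has finite index in $\Gamma$, so it satisfies (A) or (B). By Lemma 2.4, every $\rho_v$ is arboreal. Theorem 4.1 now gives the required lift. ∎

## 7. Proof of Theorem 4.6

**Lemma 7.1.** *Let a finite group $F$ act analytically on closed connected surfaces $S_0,S_1$ of genus at least two, preserving analytic area forms $\omega_0,\omega_1$ of equal total area. Suppose that an orientation-preserving diffeomorphism $f:S_0\to S_1$ is equivariant up to isotopy. Then $f$ is isotopic to an equivariant analytic diffeomorphism that pulls $\omega_1$ back to $\omega_0$.*

*Proof.* Choose analytic Riemannian metrics and average them over $F$. Replace them by the conformally equivalent hyperbolic metrics. These are invariant by uniqueness and analytic by elliptic regularity.

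The homotopy class of $f$ contains a unique harmonic map $h$, and this map is a diffeomorphism [Sa], [SY]. It is equivariant by uniqueness and analytic by elliptic regularity. Being homotopic to $f$, it is isotopic to $f$.

The form $h^*\omega_1-\omega_0$ is analytic, invariant, and has integral zero. Hence it equals $d{*}du$ for a unique function $u$ of mean zero, and $u$ is analytic and invariant. Apply Moser's method as in Lemma 3.1 with $\beta=*du$. It gives an equivariant analytic diffeomorphism $k$, isotopic to the identity, with $k^*h^*\omega_1=\omega_0$. The map $hk$ has the required properties. ∎

**Proof of (1).** Let $\mathcal A$ be the group of analytic diffeomorphisms of $S$ preserving $\omega$. We check the hypotheses of Lemma 2.1 for $\mathcal A\to\operatorname{Mod}(S)$.

Lemma 7.1 with trivial $F$ shows that this map is onto.

By Theorem 1.1, a finite subgroup is realized by isometries of a hyperbolic metric. These are analytic in the analytic structure of that metric and preserve its area form. Rescale the form to have the same total area as $\omega$. Lemma 7.1, with trivial $F$ and $f=\mathrm{id}$, then conjugates the realization into $\mathcal A$. This proves (E).

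Finally, apply Lemma 7.1 with $f=\mathrm{id}$ to two sections over the same finite subgroup. This proves (U).

**Proof of (2).** If $H$ is virtually cyclic, then it is realized by (1).

Conversely, suppose that $H$ is realized by analytic diffeomorphisms. By Theorem 2.2(1), it has an abelian subgroup $H_0$ of finite index. Some element of $H_0$ has a pseudo-Anosov component. Let $f$ be the diffeomorphism realizing this element. Its action on $\pi_1S$ has exponential growth, so $f$ has positive topological entropy [FLP, Exposé 10].

We use the following known consequence of the work of A. Katok [Ka], see [CC] and [FH2]: *an analytic diffeomorphism of a closed connected surface with positive topological entropy has virtually cyclic centralizer in the group of analytic diffeomorphisms.* The realization of $H_0$ lies in the centralizer of $f$. Hence $H_0$, and therefore $H$, is virtually cyclic. ∎
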